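\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\gz}{\mathsf{g}}
\newcommand{\Nash}{\mathrm{Nash}}

\title[Extended states for random walk among random traps]{Extended states at the edge of the spectrum for random walk among random traps on $\Z^3$}
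\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\tau_x)_{x\in\Z^3}$ be i.i.d.\ random variables bounded away from zero, and consider the walk that jumps from $x$ to each neighbour at rate $1/\tau_x$. Under a density and a moment assumption, we prove that the spectrum of its generator is almost surely purely absolutely continuous in a neighbourhood of zero. The disorder is not assumed to be small. Equivalently, the low-frequency vibrations of a three-dimensional harmonic crystal with random masses are extended.
\end{abstract}

\maketitle

\section{Introduction}

Attach i.i.d.\ positive random variables $\tau_x$ to the sites of $\Z^3$, and write $\P$ for their law. The \emph{random walk among random traps}, or Bouchaud's model \cite{Bo}, has generator
$$
\cL f(x)=\frac1{\tau_x}\Delta f(x)=\frac1{\tau_x}\sum_{y\sim x}(f(y)-f(x)).
$$
This is the case $a=0$ of the family studied by Mourrat \cite{Mo}. The operator $-\cL$ is self-adjoint and non-negative on $\ell^2(\Z^3,\tau)$. Let $\mu_x$ be the spectral measure of the unit vector supported at $x$. Our aim is to determine the type of these measures near $0$, the end of the spectrum that governs the walk at large times.

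\medskip\noindent\textbf{Assumption 1.} We have $\tau_0\ge1$, and $\tau_0$ has a density $\mathsf f$ with $\sup_t t\,\mathsf f(t)<\infty$.

\smallskip\noindent\textbf{Assumption 2.} We have $\E[\tau_0^q]<\infty$, where $q$ is the numerical constant fixed in \eqref{scales}.

\begin{thm}\label{main}
Under Assumptions 1 and 2, there exists $\lambda_0>0$ such that for almost every environment:
\begin{enumerate}
\item the spectrum of $-\cL$ in $[0,\lambda_0]$ is purely absolutely continuous;
\item for every $x$, the density of $\mu_x$ is positive almost everywhere on $[0,\lambda_0]$.
\end{enumerate}
\end{thm}

The theorem covers every bounded density supported in a compact subset of $(0,\infty)$, after a change of units. It also covers the usual trap law $\P[\tau_0>t]=t^{-\alpha}$ when the temperature $\alpha$ is large.

The same operator describes a crystal with masses $\tau_x$, whose equation of motion is $\tau_x\ddot u_x=\Delta u_x$, and this suggests why the result should hold. A wave of frequency $\sqrt\lambda$ has wavelength $\lambda^{-1/2}$ and mean free path $\lambda^{-2}$. It is thus weakly scattered however large the fluctuations of $\tau$ are. Beyond the mean free path it should diffuse, and since diffusion in $\Z^3$ is transient, interference should not be able to stop it. That low-frequency modes are extended in three dimensions was predicted by John, Sompolinsky and Stephen \cite{JSS}, and is an input of the theory of heat transport in disordered crystals \cite{C+}.

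For trap models, the nature of the spectrum near its edge is a question of Ben Arous and \v Cern\'y \cite{BC}. Spectral results are available on the complete graph \cite{BF} and in dimension one \cite{Fa}. On $\Z^d$, Mourrat \cite{Mo} found the order of the principal Dirichlet eigenvalue in a box of size $n$, which is $n^{-2}$ for $d=3$ and $\alpha>3/2$. Such estimates concern distances of one wavelength, and do not decide the spectral type. Neither do the kinetic and diffusive limits of \cite{LS,ESY,BDH}, which reach distances polynomial in the inverse strength of the disorder.

The closest work is the recent preprint of OpenAI \cite{Op}. It obtains absolutely continuous spectrum for the Anderson model on $\Z^d$, $d\ge3$, with uniformly distributed potential, on a fixed energy window inside the band and for small enough coupling. Our eigenvalue equation $-\Delta\psi=\lambda\tau\psi$ is an Anderson equation too. However, the coupling and the distance to the band edge are both of order $\lambda$, so that no fixed window applies. Moreover, the law of the potential is general and may be unbounded.

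We use no result of \cite{Op}, but several ideas of our proof appear there first. These are: replacing unrevealed randomness by a self-consistent damping; following three features of the resolvent, namely its entrywise square, the fourth moments of its rows, and the electrical network given by the Ward identity; neutralising a bad region by revealing well-chosen sites around it; and the scheme of the final passage to spectral measures (see also \cite{JL}). Related quantities are used in \cite{BDH}. The self-consistency condition is the coherent potential condition of \cite{So,Ta}, and our treatment of bad cubes follows \cite{FS}.

The construction of \cite{Op} reveals the binary digits of uniform variables, and keeps at least half of the sites damped. Here each variable is revealed at once, and the damped sites, which we call \emph{terminals}, become sparser and sparser. Revealing a terminal acts on the network, on average, as the star--mesh transformation. The main new points are a selection rule under which this thinning improves the resolvent (Section~\ref{s:round}), an isoperimetric argument that glues local estimates on the network (Section~\ref{s:glue}), and initial estimates valid at the band edge (Section~\ref{s:first}).

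\medskip\noindent\textbf{Remark.} Our value of $q$ is enormous, and we say nothing about small $\alpha$ or about the dynamics with $a>0$. The proof is also restricted to $d=3$. In higher dimension, the estimate \eqref{init} is too weak to start the induction.

\medskip
Section~\ref{s:net} introduces terminals, and Section~\ref{s:round} studies one round of thinning. Section~\ref{s:scale} sets up an induction on scales, whose two remaining inputs are proved in Sections~\ref{s:glue} and~\ref{s:first}. Its outcome is Theorem~\ref{induction}, from which Theorem~\ref{main} is deduced in Section~\ref{s:spec}.

\medskip\noindent\textbf{Notations.} We write $B(x,r)$ for the cube $\{y\in\Z^3:|y-x|\le r\}$, where $|\cdot|$ is the supremum norm. From now on, $\ell^p$ norms refer to the counting measure, $\|\cdot\|$ is the $\ell^2$ or the operator norm, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. Functions are identified with diagonal matrices. Inequalities between matrices are in the sense of quadratic forms, and $X|_A$ is the principal submatrix of $X$ on $A$. Constants $c,C$ depend only on the law of $\tau_0$. The number $\lambda>0$ is small, and $o(1)$ refers to $\lambda\to0$, uniformly over all scales.

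\section{Terminals and their network}\label{s:net}

\subsection{States}
Set
\begin{equation}\label{scales}
\gamma=10^8,\qquad q=5\gamma^3,\qquad N_0=\lceil\lambda^{-10/\gamma}\rceil,\qquad N_{n+1}=N_n^\gamma .
\end{equation}
When working at \emph{level} $n$, we write
$$
N=N_n,\qquad L=N^\gamma,\qquad L'=L^\gamma,\qquad r=\sqrt{L'},\qquad W=L'^{10\gamma},
$$
and $\Lambda$ is a cube of radius $10L'$. A quantity is \emph{negligible} if it is $O(N^{-a})$ for every $a$, uniformly in $n$ and $\lambda$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Union bounds over $N^C$ such events will be implicit.

Let $\bar\tau$ and $(\sigma/\lambda)^2$ be the mean and variance of $\tau_0$ given $\tau_0\le N_0$. Put
$$
H=\sigma^{-1}(-\Delta-\lambda\bar\tau),\qquad \omega_x=\lambda(\bar\tau-\tau_x)/\sigma,
$$
so that $\sigma(H+\omega)=-\Delta-\lambda\tau$. The law $\mu$ of $\omega_0$ given $\tau_0\le N_0$ has mean $0$, variance $1$, fourth moment at most $C$, and support in $[-CN_0,CN_0]$. With $I(z)=(-\Delta-z)^{-1}(0,0)$, define
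$$
\zeta_*=-\sigma I(\lambda\bar\tau+i0),\qquad b=-\Im\zeta_* .
$$
Then $\sigma\asymp\lambda$, $|\zeta_*|\le C\lambda$ and $b\asymp\lambda^{3/2}$. In particular $b\ge1/L$, and $b\ge1/N$ if $n\ge1$.

A \emph{state} consists of a set $K\subset\{x:\tau_x\le N_0\}$ of \emph{terminals}, and of numbers $(\zeta_x)_{x\in K}$ with $|\zeta_x-\zeta_*|\le4b/N_0$. We write $\Gamma_x=-\Im\zeta_x=b(1+o(1))$. The potential $V$ of the state equals $\zeta$ on $K$ and $\omega$ elsewhere. For a cube $B$, let $G^B$ be the inverse of $(H+V)|_B$, a complex symmetric matrix.

\begin{lem}\label{wegner}
Almost surely, $G^B$ exists for all cubes and all states. With probability at least $1-CL'^{-4\gamma-1}$, we have $\|G^B\|\le W$ for all cubes $B\subset\Lambda$ and all states.
\end{lem}
\begin{proof}
Suppose that $(H+\omega)|_B$ has an inverse of norm at most $W_0$. Let $\|\psi\|=1$ and $\eps=\|(H+V)|_B\psi\|$. Taking the imaginary part of the quadratic form gives $b\|\1_K\psi\|^2\le2\eps$, hence
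$$
1/W_0\le\eps+CN_0\sqrt{\eps/b}.
$$
By Wegner's estimate \cite{AW}, the supposition fails with probability at most $C|B|/W_0$. Take $W_0=L'^{4\gamma+8}$ and sum over the cubes.
\end{proof}

Until the end of Section~\ref{s:first}, we take the bound $\|G^B\|\le W$ for granted. Formally, a random sequence of states is stopped if it violates this bound, and our probability estimates concern the event that the conclusion holds or that such a violation occurs. We never condition on the event of Lemma~\ref{wegner}.

\subsection{The network}
Write $G=G^\Lambda$, and $K$ for $K\cap\Lambda$. The Ward identity $\Im G=G^*\1_K\Gamma G$ gives $\|G|_K\|\le2/b$. Let $T$ be $G|_K$ with its diagonal set to zero, and let $T_x$ be its rows. Define conductances by
$$
c_{xy}=b^{-2}\Gamma_x\Gamma_y|T_{xy}|^2,\qquad
c_x=\sum_{y\in K}c_{xy}=b^{-2}\Gamma_x\big(\Im G_{xx}-\Gamma_x|G_{xx}|^2\big).
$$
The \emph{offset} of a terminal $x$ is $(|\zeta_x-\zeta_*|+|G_{xx}+\zeta_*|)/b$. We will distinguish a set $A\subset K$ of \emph{active} terminals, whose offsets will be at most $4/N_0$. For those, both $c_x$ and $\|T_x\|$ are $1+o(1)$. Put $Q=(T_{xy}^2)_{x,y\in A}$. For $\ph:A\to\R$, extended by zero to $K$, let
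\begin{equation}\label{form}
\begin{split}
\cE(\ph)&=\frac12\sum_{x,y\in K}c_{xy}(\ph_x-\ph_y)^2\\
&=b^{-2}\sum_{x\in A}\Gamma_x\Im G_{xx}\,\ph_x^2-b^{-2}\sum_{x,y\in A}\Gamma_x\Gamma_y|G_{xy}|^2\ph_x\ph_y .
\end{split}
\end{equation}
Note that $\cE(\ph)\asymp\|[T,\ph]\|_\HS^2$. The matrix of $\cE$ is $\mathsf L=\mathsf D-\mathsf C$, where $\mathsf D=(c_x)_{x\in A}$ is diagonal and $\mathsf C=(c_{xy})_{x,y\in A}$. Its inverse $g$ is the Green function of the walk with jump rates $c_{xy}$, killed on leaving $A$. We say that $\Nash(\kappa,\theta)$ holds if $g$ exists and, for all $f$,
$$
\langle f,gf\rangle\le(1+\kappa)\langle f,\mathsf D^{-1}f\rangle+\theta\|f\|_1^2 .
$$
In that case $\cE(\ph)\ge N^{-C}\|\ph\|^2$ (we always have $\kappa,\theta\le2$). By \eqref{form}, a negligible change of $G|_A$ then has a negligible relative effect on $\cE$ and $g$. Moreover, for $f\ge0$,
\begin{align}
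\sum_xf_x\ph_x^2&\le C(\|f\|_\infty+\theta\|f\|_1)\,\cE(\ph),\label{hardy}\\
\|\mathsf Cf\|^2&\le C\kappa\|f\|^2+C\theta\|f\|_1^2.\label{smooth}
\end{align}
The first inequality is a bound on $\|f^{1/2}gf^{1/2}\|$. For the second, $2\langle f,\mathsf Df\rangle\le\cE(f)+\langle\mathsf Df,g\mathsf Df\rangle$ shows that $\langle f,\mathsf Cf\rangle$ is at most the right side of \eqref{smooth}, and we apply this to $f+\mathsf Cf$.

Let $\gz=(-\Delta)^{-1}$ on $\Z^3$. The inequality $g\le M\gz|_A$ means that every $\ph$ on $A$ has an extension $U\in\ell^6(\Z^3)$ with $\|\nabla U\|^2\le M\cE(\ph)$. It implies the Sobolev inequality $\|\ph\|_6^2\le CM\cE(\ph)$. By Nash's argument \cite{CKS}, we then have $e^{-t\mathsf L}(x,y)\le C(M/t)^{3/2}$, so that
\begin{equation}\label{tail}
\int_s^\infty e^{-t\mathsf L}(x,y)\,dt\le CM^{3/2}s^{-1/2}.
\end{equation}
This is how transience will be used.

\subsection{Closing a terminal}
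To \emph{close} $k\in K$ is to reveal $\omega_k$ and remove $k$ from $K$. All our decisions will depend only on the revealed values, on the initial set of terminals and on independent coins. Given the past, the $(\omega_k)_{k\in K}$ are therefore i.i.d.\ with law $\mu$. Closing $k$ changes $G$ into
\begin{equation}\label{rankone}
G'_{xy}=G_{xy}+w\,G_{xk}G_{ky},\qquad w=-\frac{\omega_k-\zeta_k}{1+(\omega_k-\zeta_k)G_{kk}} .
\end{equation}
For active $k$, we have $|w|\le CN$, $\E|w|^2=1+o(1)$ and $\E|w|^4\le C$, the expectations being over $\omega_k$. The \emph{bias} of $k$ is $\beta_k=\E w=F(\zeta_k,G_{kk})$, where for $|\zeta|,|s|\le\sqrt\lambda$,
$$
F(\zeta,s)=-\int\frac{\omega-\zeta}{1+(\omega-\zeta)s}\,d\mu(\omega)=\zeta+s+O(|\zeta|^2+|s|^2).
$$
Both partial derivatives of $F$ are $1+o(1)$. For distinct $x,y\in K\setminus\{k\}$,
\begin{equation}\label{starmesh}
c'_{xy}=c_{xy}+\xi\,\frac{c_{xk}c_{ky}}{c_k}+2b^{-2}\Gamma_x\Gamma_y\Re\big(w\ov T_{xy}T_{xk}T_{ky}\big),
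\end{equation}
where $\xi=|w|^2b^2c_k/\Gamma_k^2\le CN^2$. Computing $\Im(1/w)$ from \eqref{rankone}, we find
$$
\xi=1+2\Re(wG_{kk})+\Im w/\Gamma_k,\qquad\text{so that}\qquad\E\xi=1+O(|\beta_k|/b).
$$
When the bias vanishes, the mean of \eqref{starmesh} is thus the star--mesh transformation, which preserves $g$ on $A\setminus\{k\}$.

\subsection{Decay}
Consider on $\Lambda$ the pseudo-distance
$$
\dd(y,z)=\min\big(|y-z|,\ \mathrm{dist}(y,\Lambda^c)+\mathrm{dist}(z,\Lambda^c)\big).
$$
We say that $G$ has \emph{range} $\rho$ if $G_{yz}$ is negligible whenever $\dd(y,z)\ge\rho$. A site $y$ is \emph{$R$-damped} if every solution of $(H+V)\psi=0$ in $B(y,R)$ satisfies $|\psi(y)|\le\frac12\max_{B(y,R+1)}|\psi|$. This depends only on $V$ in $B(y,R)$.

\begin{lem}\label{decay}
\begin{enumerate}
\item Let $x\in B\subset\Lambda$. If $G_{\cdot x}$ is negligible on the outer boundary of $B$, then $G^B_{\cdot x}-G_{\cdot x}$ is negligible on $B$.
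\item If $G$ has range $\rho$, all sites at distance at least $3\rho$ from $\Lambda^c$ are $\rho$-damped.
\item If $B(y,a+NR)\subset\Lambda$ and all $x$ with $a\le|x-y|\le a+NR$ are $R$-damped, then $G_{yz}$ is negligible for $|z-y|>a+NR$.
\item If all sites at distance at least $3R$ from $\Lambda^c$ are $R$-damped, except in $j$ cubes of radius $\ell$, then $G$ has range $20(j+1)(\ell+NR)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the resolvent identity. For (2), with $B=B(y,\rho)$, write $\1_B\psi=G(H+V)\1_B\psi$. The function $(H+V)\1_B\psi$ is supported at distances $\rho$ and $\rho+1$ from $y$, and is bounded by $6\sigma^{-1}\max_{B(y,\rho+1)}|\psi|$.

For (3), let $B=B(y,a+NR/2)$. Iterating the damping property gives $|G_{\cdot z}|\le2^{-\lfloor N/5\rfloor}W$ on the outer boundary of $B$. We then express $G_{yz}$ through these boundary values and $G^B$.

In (4), if $\dd(y,z)\ge20(j+1)(\ell+NR)$, one of the two points is at least half as far from $\Lambda^c$. Some annulus around it as in (3) avoids the $j$ cubes.
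\end{proof}

\section{One round of thinning}\label{s:round}

Write $G^{[x]}=G^{B(x,r)}$. Given a state, a set $A$ of active terminals and $u>0$, a \emph{round} with parameter $u$ consists of three local operations.
\begin{itemize}
\item \emph{Tuning.} Replace $\zeta_x$ by $\zeta_x-F(\zeta_x,G^{[x]}_{xx})$, simultaneously for all $x\in A$, and do this $N$ times. (An update that is undefined, or not allowed in a state, is skipped.)
\item \emph{Selection.} Each site tosses a coin with success probability $N^{-6}$. A \emph{rival} of $x\in A$ is a terminal $y\in A\cap B(x,r)$, $y\ne x$, with $|G^{[x]}_{xy}|^4>N^{-5}b^2u^2$. Let $S$ be the set of successful $x\in A$ that have no successful rival.
\item \emph{Closing.} Close all terminals of $A\setminus S$. The new active set is $S$.
\end{itemize}
We call the state \emph{$(u,\rho)$-regular} if $G$ has range $\rho$, $\|Q\|\le u^{1/3}$, and for all $x\in A$,
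$$
\sum_{y\in A}|T_{xy}|^4\le b^2u^2,\qquad|\beta_x|\le bu^{9/10}.
$$

\begin{prop}\label{round}
Let $L^{-2000}\le u\le N^{-100}$ and $N^{12}\rho\le r$, and let $A$ be at distance at least $2r$ from $\Lambda^c$. Assume that the state is $(u,\rho)$-regular, that the offsets on $A$ are at most $3/N_0$, and that $\Nash(N^{-20},N^{-20}b^2u^2)$ holds. Then each active terminal has at most $CN^5$ rivals, and w.o.p.:
\begin{enumerate}
\item the new state is $(u/N,N^{11}\rho)$-regular;
\item for $x\in S$, the numbers $\zeta_x$ and $G_{xx}$ have moved by at most $bN^{-70}$;
\item the new Green function of the network is at most $(1+N^{-28})g|_S$;
\item every cube that contained $j\ge N^{30}$ active terminals keeps at least $N^{-6}j/2$.
\end{enumerate}
\end{prop}

The rest of this section is the proof. Let $m=4\gamma^2$, so that $|\Lambda|^{1/m}\le N$.

\subsection{Tuning}
Suppose that $\zeta$ is changed on $A$ by at most $\delta b$, with $\delta\le u^{4/5}$. We have $G'-G=-G(\zeta'-\zeta)G'$ and $\|G'|_K\|\le2/b$. Hence the active rows move by $O(\delta)$ in $\ell^2(K)$, then by $O(\delta b)$ in $\ell^\infty(A)$, and so by $O(\delta\sqrt b)$ in $\ell^4(A)$. By Schur's test, $Q$ moves by $O(\delta)$. By the Leibniz rule for $[\,\cdot\,,\ph]$, the form $\cE$ changes by a factor $1+O(\delta)$. Since $\|G|_K(\zeta'-\zeta)\|\le2\delta$, the Neumann series shows that $G'$ has range $N\rho$. By Lemma~\ref{decay}(1), we may therefore replace $G^{[x]}$ by $G$ in the rules, up to negligible errors.

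Consider now one iteration, so that $\zeta'-\zeta$ is $-\beta$ up to such an error. The matrix $(G_{xk}G'_{kx})_{x,k\in A}$ has norm $o(1)$ on $\ell^2$ and $O(1)$ on $\ell^\infty$, hence $o(1)$ on $\ell^m$. As $\partial_\zeta F=1+o(1)$, the iteration at least halves $\|\beta\|_m$, up to a negligible error. The total change of $\zeta$ thus stays below $3Nbu^{9/10}\le bu^{4/5}$, and no update is skipped. After tuning, $\beta$ is negligible, $\|Q\|\le2u^{1/3}$ and $\sum_{y\in A}|T_{xy}|^4\le2b^2u^2$.

\subsection{Selection}
The last bound shows that each $x\in A$ has at most $CN^5$ rivals, and is the rival of at most $CN^5$ terminals. Apply Bernstein's inequality to the sum of $|T_{xy}|^4$ over the successful $y$ that are not rivals of $x$. Apply the matrix Chernoff inequality \cite{Tr2} to the sum of $Q_{\cdot y}Q_{\cdot y}^*$ over successful $y$, whose terms have norm at most $2b^2u^2$. We get w.o.p.
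\begin{equation}\label{selected}
\sum_{y\in S}|T_{xy}|^4\le N^{-4}b^2u^2\quad(x\in S),\qquad\|Q|_S\|\le N^{-2}u^{1/3}.
\end{equation}
For fixed $f\ge0$ on $A$, the sum $\sum_{y\in S}f_y$ has mean $(1+o(1))N^{-6}\|f\|_1$. By the bounded differences inequality, it is w.o.p.\ within $N^6\|f\|$ of its mean. This proves part (4), and also that
\begin{equation}\label{sx}
s_x:=\sum_{y\in S\cup(K\setminus A)}c_{xy}\ge N^{-6}/2\qquad(x\in A).
\end{equation}

\subsection{Closing}
We condition on $S$, and close the terminals of $A\setminus S$ one at a time in uniformly random order. Symbols now denote current values, and the superscript $0$ denotes values before the first closure.

For an adapted scalar or matrix quantity, let $\Delta_k$ be its increment if $k$ is closed next. Its \emph{drift} is $\sum_k\E\Delta_k$, where $k$ runs over $A\setminus S$. We say that its \emph{noise} is at most $v$ if $\|\Delta_k\|\le v$ and both $\sum_k\E\Delta_k\Delta_k^*$ and $\sum_k\E\Delta_k^*\Delta_k$ have norm at most $v^2$. When $j$ terminals remain to be closed, each is chosen with probability $1/j$, and $\sum_j1/j=O(\log N)$. So the drift contributes at most $O(\log N)$ times its largest value. By Freedman's inequality \cite{Tr1}, the martingale part w.o.p.\ stays below $N^{1/2}v$.

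Let $\rho'=N^9\rho$ and $a_x=\sum_yc_{xy}\min(1,\dd(x,y)/\rho')$. We stop as soon as one of the following fails, $x$ being any active terminal:
\begin{enumerate}
\item[(a)] $\sum_{y\in A}|T_{xy}-T^0_{xy}|^4\le N^{-4}b^2u^2$;
\item[(b)] $|G_{xx}-G^0_{xx}|\le N^4bu$;
\item[(c)] $\|Q-Q^0|_A\|\le N^2\sqrt u$;
\item[(d)] $g\le(1+N^{-29})g^0|_A$;
\item[(e)] $a_x\le s_x/N$.
\end{enumerate}
We show that w.o.p.\ none of them does. Before stopping, $|\beta_x|\le\delta b$ with $\delta=CN^4u$, and $\Nash(2N^{-20},\theta)$ holds with $\theta=2N^{-20}b^2u^2$. Regard $\beta$ as a diagonal matrix supported on $A\setminus S$. For $x\in A$,
\begin{equation}\label{TbT}
\|(T\beta T)_x\|\le C\delta,\qquad\|(T\beta T)_x\|_{\ell^\infty(A)}\le C\delta b .
\end{equation}
Let $D_x$ be the diagonal matrix with entries $T_{xy}\1_A(y)$. The basic source of smallness is
\begin{equation}\label{key}
\|D_xT\|^2=\big\|T^*|D_x|^2T\big\|\le\|T\|\,\big\||D_x|^2T\big\|_\HS\le Cb^{-1}\cdot bu=Cu .
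\end{equation}

\emph{Condition} (a). Let $Y=T_x-T_x^0$ on $A$, $Z=N^{-4}b^2u^2$, and $P_y=\sum_{k\in A}|T_{xk}|^2|T_{ky}|^2$ for $y\in A$. By \eqref{smooth}, $\|P\|^2\le CN^{-16}Z$. The increment of $\|Y\|_4^4$ is at most
$$
4\Re\Big(wT_{xk}\sum_y|Y_y|^2\ov Y_yT_{ky}\Big)+CN^2|T_{xk}|^2\sum_y|Y_y|^2|T_{ky}|^2+CN^4|T_{xk}|^4b^2u^2 .
$$
The last two terms sum over $k$ to at most $CN^2Z^{1/2}\|P\|+CN^4b^4u^4\le CN^{-6}Z$. By \eqref{TbT}, the first term has drift at most $CZ^{3/4}\delta\sqrt b\le N^{-6}Z$. By the Cauchy--Schwarz inequality, its squares sum to at most $CN^2Z^{3/2}\|P\|\le CN^{-6}Z^2$. Hence $\|Y\|_4^4\le N^{-2}Z$ w.o.p.

\emph{Condition} (b). The increment of $G_{xx}$ is $wQ_{xk}$. The noise is $O(Nbu)$, so the vector of martingale parts has $\ell^m$ norm at most $N^3bu$. The vector of drifts is $(\sum_kQ_{xk}\beta_k)_x$. Here $|\beta_k|\le2|G_{kk}-G_{kk}^0|$ up to a negligible error, and the norm of $Q$ on $\ell^m$ is at most $C\|Q\|^{2/m}=o(1/\log N)$. Gronwall's lemma gives the bound $2N^3bu$.

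\emph{Condition} (c). On the remaining active terminals, the increment of $Q$ is the off-diagonal part of $2wD_kTD_k+w^2Q_{\cdot k}Q_{k\cdot}$. (We freeze the entries whose indices have been closed.) The first term has drift $(2T_{xy}(T\beta T)_{xy})_{x,y}$, of norm $O(\delta)$ by \eqref{TbT} and Schur's test. Its noise is $O(N\sqrt u)$, by \eqref{key} and $\sum_k|D_k|^2\le C$. The second term has drift $O(\|Q\|^2)=O(u^{2/3})$ and noise $O(N^2u)$. This gives (c).

\emph{Condition} (d). By \eqref{starmesh}, the new matrix $\mathsf L'$ is the Schur complement obtained by eliminating $k$ from $\mathsf L+(\xi-1)\mathsf M_k+\Re(w\mathsf B_k)$, where $\mathsf M_k$ and $\mathsf B_k$ are the symmetric matrices of the forms
\begin{align*}
\mathsf M_k(\ph)&=\frac12\sum_{x,y\in K}\frac{c_{xk}c_{ky}}{c_k}(\ph_x-\ph_y)^2=\min_t\sum_{x\in K}c_{xk}(\ph_x-t)^2,\\
\mathsf B_k(\ph)&=b^{-2}\sum_{x,y\in K}\Gamma_x\Gamma_y\ov T_{xy}T_{xk}T_{ky}(\ph_x-\ph_y)^2 .
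\end{align*}
Taking $t=\ph_k$ gives $\sum_k\mathsf M_k\le2\mathsf L$. Taking $t=0$ and using \eqref{hardy} gives $\mathsf M_k\le Cu\mathsf L$. By the Leibniz rule,
$$
\Big|\sum_k\beta_k\mathsf B_k(\ph)\Big|\le C\|[T,\ph]\|_\HS\,\|[T\beta T,\ph]\|_\HS\le C\delta\,\cE(\ph).
$$
Let $\Xi_{xy}=b^{-1}\Gamma_y\ov T_{xy}(\ph_x-\ph_y)$. Then $\|\Xi\|_\HS^2\le C\cE(\ph)$, and $(\mathsf B_k\ph)_x=2b^{-1}\Gamma_xT_{xk}(\Xi T)_{xk}$ for $x\in A$. From \eqref{key} and the Cauchy--Schwarz inequality respectively,
$$
\sum_k\|\mathsf B_k\ph\|^2\le Cu\,\cE(\ph),\qquad\sum_k\|\mathsf B_k\ph\|_1^2\le C\|\Xi T\|_\HS^2\le Cb^{-2}\cE(\ph).
$$
The Nash inequality turns this into $\sum_k\|g^{1/2}\mathsf B_k\ph\|^2\le Cu\,\cE(\ph)$. Altogether, the matrices $\mathsf n_k=g^{1/2}\big((\xi-1)\mathsf M_k+\Re(w\mathsf B_k)\big)g^{1/2}$ satisfy
\begin{equation}\label{nk}
\|\mathsf n_k\|\le CN^2\sqrt u,\qquad\Big\|\sum_k\E\mathsf n_k\Big\|\le C\delta,\qquad\sum_k\E\mathsf n_k^2\le CN^4u .
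\end{equation}
Put $p=N^{31}$, $X=g^{1/2}(g^0|_A)^{-1}g^{1/2}$ and $\Psi=\operatorname{Tr}X^p$. The new Green function is the restriction of $g^{1/2}(1+\mathsf n_k)^{-1}g^{1/2}$ to $A\setminus\{k\}$. We use the interlacing of generalised eigenvalues under restriction, and then the Lieb--Thirring inequality $\operatorname{Tr}(XY)^p\le\operatorname{Tr}X^pY^p$ for positive matrices \cite{Bh}. They give
$$
\Psi'\le\operatorname{Tr}X^p(1+\mathsf n_k)^{-p}\le\operatorname{Tr}X^p(1-p\mathsf n_k+2p^2\mathsf n_k^2).
$$
By \eqref{nk}, the drift of $\Psi$ is at most $\Psi/N$, so the stopped process has mean at most $2|\Lambda|$. Thus $\Psi\le e^N$ w.o.p., and $\|X\|\le\exp(N^{-30})$.

\emph{Condition} (e). Since $G^0$ has range $N\rho$, \eqref{sx} gives $a_x^0-s_x^0/N\le-N^{-7}/4$. Under the exact star--mesh transformation at $k$, the triangle inequality shows that $a_x$ increases by at most $c_{xk}a_k/c_k$, while $s_x$ increases by at least $c_{xk}(s_k-c_{kx})/c_k$. By \eqref{starmesh} and \eqref{TbT}, the drift of $a_x-s_x/N$ is therefore at most
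$$
\sum_k\frac{c_{xk}}{c_k}(a_k-s_k/N)+C\delta\le C\delta .
$$
Its noise is $O(N^2\sqrt u)$ by \eqref{key}. So it stays negative w.o.p.

Together with \eqref{selected}, conditions (a)--(d) prove the proposition, except for the statement on the range.

\subsection{The range}
Let $\pi$ equal $1$ on the current terminals and $W^{-2}$ elsewhere, and put $\hat G=\pi G\pi$. Then $\|\hat G\|\le C/b$. For active $k$, the column $\hat G_{\cdot k}$ has squared norm at most $C$. By (e), at most $C/N$ of it lies at $\dd$-distance $\rho'$ or more from $k$.

Fix $y_0\in\Lambda$ and let $f=\dd(y_0,\cdot)$. After $i$ closures, define
$$
\Phi_i(t)=\sup_s\E\big[\|\1_{f\le s}\hat G\1_{f\ge s+t}\|_\HS^2\ ;\ \text{not stopped}\big].
$$
Write $P=\1_{f\le s}$ and $P'=\1_{f\ge s+t}$, with $t\ge2\rho'$. Since $\pi$ only decreases, the drift of $\|P\hat GP'\|_\HS^2$ is at most
$$
2\|P\hat GP'\|_\HS\,\|P\hat G\beta\hat GP'\|_\HS+C\sum_k\|P\hat G_{\cdot k}\|^2\,\|P'\hat G_{\cdot k}\|^2 .
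$$
In both terms, split the intermediate index $k$ according to whether $f(k)\le s+t/2$. The first term then has mean at most $C\delta\Phi_i(t/2)$. In the second, the indices with $f(k)\le s+\rho'$ contribute at most $C\Phi_i(t-\rho')$, and those with $s+\rho'<f(k)\le s+t/2$ at most $C\Phi_i(t/2)/N$. The other half is symmetric. If $j$ terminals remain to be closed, we obtain
$$
\Phi_{i+1}(t)\le\Phi_i(t)+\frac Cj\Big(\Phi_i(t-\rho')+\frac1N\Phi_i(t/2)\Big).
$$
Let $l=\lfloor\log_2N\rfloor$ and $\psi(t)=\min(1,(2l\rho'/t)^l)$. For $t\ge2l\rho'$, we have $\psi(t-\rho')\le2\psi(t)$ and $\psi(t/2)\le N\psi(t)$, and $\Phi_0(t)$ is negligible. For smaller $t$, we have $\Phi_i(t)\le C|\Lambda|/b^2$. As $\prod_j(1+C/j)\le N^C$, induction gives $\Phi_i(t)\le N^C\psi(t)$ up to a negligible term. For $t=N^{11}\rho$, this is negligible. Markov's inequality and a union bound over $y_0$ complete the proof of Proposition~\ref{round}.

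\section{From one scale to the next}\label{s:scale}

\subsection{The exploration}
We construct a state on $\Z^3$ at each level $n$, with set of terminals $K_n$. At level $0$, we take $K_0=\{x:\tau_x\le N_0\}$ and $\zeta\equiv\zeta_*$, and all sites are called good.

Let $R=N^{12000}$ and $\eps_n=N_0^{-1}+\sum_{j<n}N_j^{-2}$. At a level $n\ge1$, a site $y$ is \emph{good} if the following conditions hold, and \emph{bad} otherwise. They refer to the Green function $G^{B(y,L)}$ and to the active set $A_y=K_n\cap B(y,L/4)$.
\begin{enumerate}
\item[(G1)] All sites of $B(y,L/2)$ are $R$-damped, and each cube of radius $R$ in $B(y,L/4)$ contains a terminal.
\item[(G2)] On $A_y$, the offsets are at most $\eps_n$, the biases and the entries of $T$ have modulus at most $N^{-400}$, and $\|Q\|\le N^{-200}$.
\item[(G3)] $\Nash(1,N^{-400})$ holds, and $g\le R\,\gz|_{A_y}$.
\end{enumerate}

To pass to level $n+1$, call a terminal \emph{passive} if it is within distance $2L$ of a bad site, and active otherwise. We first perform $\nu=1002\gamma$ rounds, with parameters
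$$
u_j=N^{-100-(j-2\gamma)_+}\qquad(0\le j<\nu).
$$
We then remove the passive terminals, going through the classes of $\Z^3$ modulo $100L'$ in a fixed order. To remove $z$, let $v=(G^{[z]}_{xz})$, indexed by the other terminals $x$ of $B(z,r)$, and test whether
\begin{equation}\label{test}
\max_{x\text{ active}}|v_x|\le L^{-340}\|v\|+1/W .
\end{equation}
If the test fails, we make a \emph{trial}: we close the $L^{700}$ active terminals of $B(z,r)$ with largest $|v_x|$ (all of them if there are fewer, with ties broken lexicographically). We then recompute $v$ and test again. Once the test is passed, or after $N$ trials, we close $z$.

These rules are local. By induction, the level-$n$ state at $y$ and the goodness of $y$ depend only on the environment and the coins in $B(y,L^4)$. The law of the state is periodic. Let $d_n$ be the average of $\P[x\in K_n]$ over a period, and let $p_n=N^{-6\nu}=L^{-6012}$.

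\begin{thm}\label{induction}
If $\lambda$ is small enough, then at every level $n$, each site is bad with probability at most $L^{-4\gamma}$, and $d_{n+1}\ge(1-C/N)p_nd_n$.
\end{thm}

Fix a site $y$ and let $\Lambda=B(y,10L')$. Let $A$ be the set of active terminals in $B(y,5L')$. We call the level-$n$ state \emph{admissible} at $y$ if:
\begin{enumerate}
\item[(A1)] the bad sites of $\Lambda$ are covered by $4\gamma$ cubes of radius $2L^4$, and each cube of radius $L$ in $\Lambda$ without bad sites contains a terminal;
\item[(A2)] it is $(N^{-100},L^5)$-regular, with offsets on $A$ at most $\eps_n+N^{-3}$;
\item[(A3)] $\Nash(N^{-30},N^{-230}b^2)$ holds, and $g\le L\,\gz|_A$.
\end{enumerate}

\begin{prop}\label{step}
Given a state that is admissible at $y$, the site $y$ is w.o.p.\ good at level $n+1$, and has at most $CN^5$ rivals in each round in which it is active.
\end{prop}

\begin{prop}\label{glue}
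Let $n\ge1$. If the bad sites of $\Lambda$ are covered by $4\gamma$ cubes of radius $2L^4$, then the state is admissible at $y$.
\end{prop}

\begin{prop}\label{first}
Let $n=0$. If $\Lambda\subset K_0$, then the state is admissible at $y$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{induction}]
The hypothesis of Proposition~\ref{first} fails with probability at most $CL'^3N_0^{-q}\le CL'^{-4\gamma-1}$. If that of Proposition~\ref{glue} fails, then $\Lambda$ contains $4\gamma+1$ bad sites at mutual distances larger than $2L^4$. By induction and independence, this has probability at most $(CL'^3L^{-4\gamma})^{4\gamma+1}\le CL'^{-4\gamma-1}$. With Lemma~\ref{wegner} and Proposition~\ref{step}, we find that $y$ is bad at level $n+1$ with probability at most $L'^{-4\gamma}$.

The same bound holds for the probability that $y$ has more than $CN^5$ rivals in some round. With at most that many, it survives the round with conditional probability at least $(1-C/N)N^{-6}$. Passive terminals have density at most $CL^{3-4\gamma}$, and each causes at most $NL^{700}$ other closures. Thus $d_{n+1}\ge(1-C/N)p_nd_n-L^{-\gamma}$. By induction, $d_n\ge\frac12\prod_{j<n}p_j\ge N^{-7000}$, and the last term can be absorbed.
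\end{proof}

We now prove Proposition~\ref{step}. By (A1), there are at most $L^{13}$ passive terminals in $B(y,6L')$. Modify the exploration by leaving all terminals outside $B(y,5L')$ untouched and inactive. Each tuning iteration, selection, or removal of one of these passive terminals spreads the discrepancy with the true exploration by at most $2r$. The two therefore agree on $B(y,2L')$, and we study the modified one in $\Lambda$.

\subsection{The rounds}
Let $A_j$ be the active set after $j$ rounds, and let $g$ and $\mathsf L$ refer to the initial network. We claim that w.o.p., for all $j\le\nu$ and all $f$ supported in $A_j$,
\begin{equation}\label{nashj}
\langle f,gf\rangle\le(1+N^{-28})\langle f,\mathsf D^{-1}f\rangle+N^{-21}b^2u_j^2\|f\|_1^2 .
\end{equation}
For $j\le2\gamma$ this follows from (A3). For larger $j$, split $g=\int_0^\infty e^{-t\mathsf L}dt$ at time $s=N^{6j-30}$. By \eqref{tail}, the late part has entries at most $CL^{3/2}N^{15-3j}\le N^{-21}b^2u_j^2$.

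The early part has non-negative entries bounded by those of $g$, and row sums at most $s$. Testing (A3) on indicators of one or two points, and using $g_{xx}\ge1/c_x$, we see that $g-\mathsf D^{-1}$ has entries $O(N^{-30})$. Now $A_j$ is contained in the set of sites whose first $j$ coins succeed, which is independent of the initial state and has density $N^{-6j}$. By Bernstein's inequality, the off-diagonal row sums of the early part over this set are w.o.p.\ at most $N^{-29}$. Schur's test gives \eqref{nashj}.

We can now apply Proposition~\ref{round} $\nu$ times. Its parts (2) and (3), with \eqref{nashj}, provide the Nash inequality needed for each new round. Since $u_\nu=N^{-100}L^{-1000}$, at the end w.o.p.
\begin{equation}\label{afterrounds}
\begin{gathered}
|T_{xx'}|,\ |\beta_x|\le L^{-500}/N\quad(x,x'\in A),\qquad\|Q\|\le L^{-333},\\
\Nash(N^{-20},L^{-2000}),\qquad g\le2L\,\gz|_A ,
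\end{gathered}
\end{equation}
where the symbols again denote current values. The range of $G$ is $L^{11027}$, and the offsets have changed by at most $N^{-60}$. By (A1) and Proposition~\ref{round}(4), each cube of radius $L^{12000}$ in $B(y,L')$ still contains at least $L^{20000}$ active terminals.

\subsection{Removing the passive terminals}
This stage involves at most $L^{14}$ trials and $L^{715}$ closures. By parts (2) and (4) of Lemma~\ref{decay}, $G$ has range $L^{12000}$ throughout. Up to negligible errors, the vector tested in \eqref{test} is thus $v=(G_{xz})_{x\in K\setminus\{z\}}$.

We show that w.o.p.\ each trial, and each closure of a passive terminal, moves the entries of $G|_A$ by at most $L^{-640}$. As long as this is so, we have $|T_{xx'}|,|\beta_x|\le L^{-500}$ on $A$. Let $J$ be the set closed in a trial, and close it in any fixed order. An entry of $G|_A$ receives at most $L^{700}$ increments, of size $O(NL^{-1000})$ and mean $O(L^{-1500})$. Azuma's inequality gives the claim for trials.

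We next follow $v$ during a trial. Since the test has failed, $\|v\|\ge1/(2W)$, and we can divide $v$ by its initial norm without losing control of the errors. Initially $|v_x|\le2L^{-350}$ on $A\setminus J$, and closing $k$ adds $wv_kT_{xk}$ to $v_x$. While no active coordinate has moved by more than $L^{-450}$, the values $v_k$ at the times of closure satisfy $\sum_{k\in J}|v_k|^2\le3$. Azuma's inequality then shows that w.o.p.\ no active coordinate moves by that much. Hence at the end of the trial,
\begin{equation}\label{flat}
\max_{x\in A}|v_x|\le3L^{-350}.
\end{equation}

As the normalising factor is at most $2/b$, it follows that $|T_{xz}|\le L^{-340}$ for $x\in A$ from the end of the first trial on. In each later trial, the vectors $T_k$, $k\in J$, therefore have squared norm $1+o(1)$ on $K\setminus(J\cup\{z\})$. On this set, the final $v$ equals
$$
Y=v^{\mathrm{initial}}+\sum_{k\in J}(w-\beta_k)v_kT_k
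$$
up to a vector of norm $O(L^{-150})$, each term being evaluated when $k$ is closed. Stop this martingale if one of the preceding bounds fails. Orthogonality of its increments gives $\E\|Y\|^2\ge c$, and Burkholder's inequality gives $\E\|Y\|^4\le C$. By the Paley--Zygmund inequality, the final $v$ has norm at least $c$ with conditional probability at least $c$. In that case \eqref{flat} implies that the test is passed. So w.o.p.\ it is passed before the $N$ trials are used up.

We return to the unnormalised $v$. Closing $z$ adds $wvv^{\mathsf T}$ to $G|_{K\setminus\{z\}}$. This matrix has norm at most $2/b$ before and after, so $|w|\|v\|^2\le4/b$. Also, $w=-(\omega_z-\zeta_z)+(\omega_z-\zeta_z)^2G'_{zz}$, so $|w|\le CN^2W$. By \eqref{test}, the entries of $G|_A$ move by at most $L^{-670}$, whatever the value of $\omega_z$. The claim is proved.

It remains to control $\cE$ and $Q$ on the final active set. Each closure of this stage adds a matrix $\Theta=wvv^{\mathsf T}$ to $G$ on the remaining terminals. Since $\|G|_K\|\le2/b$, it changes $Q$ by at most $Cb^{-1}\max_{x\in A}|\Theta_{xx}|$. By the second line of \eqref{form}, it changes $\cE(\ph)$ by at most $Cb^{-1}\sum_x|\Theta_{xx}|\ph_x^2$. For $x\in A$, let $f_x$ be the sum of $|\Theta_{xx}|$ over all closures. Then
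\begin{align*}
\|f\|_\infty&\le CNL^{714-1000}+L^{13-670}\le L^{-280},\\
\|f\|_1&\le CNL^{714}+4L^{13}/b\le L^{716}.
\end{align*}
By \eqref{afterrounds} and \eqref{hardy}, the form changes by a factor $1+o(1)$, and finally $\|Q\|\le L^{-270}$.

All terminals left in $B(y,L')$ are active. Parts (1) and (2) of Lemma~\ref{decay} now give (G1)--(G3) at level $n+1$, where the roles of $N$ and $L$ are played by $L$ and $L'$. This proves Proposition~\ref{step}.

\section{Gluing good cubes}\label{s:glue}

We prove Proposition~\ref{glue}. Recall that $b\ge1/N$ here. Condition (A1) follows from (G1), and Lemma~\ref{decay}(4) shows that $G$ has range $L^5$.

Let $x\in B(y,6L')$ be good. By Lemma~\ref{decay}(3), the rows of $G$ indexed by $A_x$ are negligible beyond distance $\rho=NR$. Hence $G$ and $G^{B(x,L)}$ agree on $A_x$ up to negligible errors, and (G2), (G3) hold for $G$ with negligible losses. For $x\in A$, this gives the required bounds on the offset and the bias, and $\sum_{x'\in A}|T_{xx'}|^4\le CN^{-800}$. Cutting $\Lambda$ into cubes of side about $L/100$, we also get $\|Q\|\le CN^{-200}$. So (A2) holds.

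The difficulty in (A3) is that (G3) concerns functions vanishing outside a cube. We have to exclude that the network is cut by a wall. For a site $z$, let $\hat z$ be a nearest terminal.

\begin{lem}\label{paths}
Let $r_i=4^iR^{20}$. If $x\in B(y,6L')$ is good and $x'\sim x$, then $\hat x$ and $\hat x'$ are joined by a path of terminals in $B(x,r_9)$ along which all conductances are at least $r_0^{-4}$.
\end{lem}
\begin{proof}
Colour $z\in B(x,r_8)$ black if $\hat z$ can be reached from $\hat x$ by such a path, and white otherwise. Let $j_i$ be the number of lattice edges of $B(x,r_i)$ whose ends have different colours. If the lemma fails, then $j_0\ge1$.

Fix $i\le7$. By the isoperimetric inequality in a cube, one of the colours occupies at most $Cr_ij_{i+1}$ sites of $B(x,r_{i+1})$. Let $\chi$ be a $(1/r_i)$-Lipschitz cutoff equal to $1$ on $B(x,2r_i)$ and to $0$ outside $B(x,3r_i)$. Let $\ph=\chi$ on the terminals of that colour, and $\ph=0$ on the others. Terminals of different colours have conductance less than $r_0^{-4}$, and conductances are negligible beyond distance $\rho$. Therefore, for the form with active set $A_x$,
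$$
\cE(\ph)\le Cr_0^3\rho^3\cdot r_0^{-4}+Cr_ij_{i+1}(\rho/r_i)^2\le CR^4(1+j_{i+1})/r_0 .
$$
On the other hand, for each edge $zz'$ counted in $j_i$, any extension $U$ of $\ph$ varies by $1$ between $\hat z$ and $\hat z'$. Both points lie in $B(z,R+1)$, so $U$ has energy at least $c/R$ in this cube. Summing, we get $\|\nabla U\|^2\ge cj_i/R^4$, and (G3) gives $\cE(\ph)\ge cj_i/R^5$.

Thus $j_i\le r_0^{-1/2}(1+j_{i+1})$ for all $i\le7$. Starting from $j_0\ge1$, this yields $j_8\ge cr_0^4$, which exceeds the number of edges of $B(x,r_8)$.
\end{proof}

Given $\ph$ on $A$, set $U(z)=\ph_{\hat z}$ for good $z\in B(y,6L')$, and $U(z)=0$ otherwise. This extends $\ph$. If $U(z)\ne0$, then $z$ is within distance $R$ of an active terminal, so its neighbours are good too. The path of Lemma~\ref{paths} has at most $Cr_0^3$ steps, and each pair of terminals is used by at most $Cr_0^3$ such paths. Hence $\|\nabla U\|^2\le Cr_0^{10}\cE(\ph)$, that is,
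\begin{equation}\label{glued}
g\le R^{201}\gz|_A\le L\,\gz|_A .
\end{equation}

Finally, let $x,x'\in A$, and view $g_{xx'}$ as the mean time spent at $x'$ by the killed walk started at $x$. By \eqref{glued} and \eqref{tail}, times after $s=R^{700}$ contribute at most $N^{-400}$. Before time $s$, the walk w.o.p.\ makes at most $Ns$ jumps, each of length at most $\rho$, and so stays in $A_x$. Thus $g_{xx'}\le\tilde g_{xx'}+2N^{-400}$, where $\tilde g$ is the Green function on $A_x$. On that set,
$$
\tilde g=\mathsf D^{-1}+\mathsf D^{-1}\mathsf C\mathsf D^{-1}+\mathsf D^{-1}\mathsf C\,\tilde g\,\mathsf C\mathsf D^{-1}.
$$
By (G2) and (G3), the last two matrices have entries $O(N^{-400})$. As $g_{xx'}\ge0$, we obtain $\Nash(0,CN^{-400})$ on $A$. This proves (A3) and Proposition~\ref{glue}.

\section{The first scale}\label{s:first}

We prove Proposition~\ref{first}. Now $V=\zeta_*$ on $\Lambda$. Put $z=\lambda\bar\tau-\sigma\zeta_*$, so that
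$$
E:=\Re z=\lambda\bar\tau+O(\lambda^2),\qquad\Im z=\sigma b\asymp\lambda^{5/2}.
$$
By the Combes--Thomas estimate \cite{AW}, $G$ decays exponentially at rate $c\lambda^{5/2}$. It thus has range $L$, and on $A$ it agrees with $\sigma(-\Delta-z)^{-1}$ up to negligible errors. We may work with this last operator and with all of $\Z^3$ active, since shrinking the active set can only decrease $g$. Its symbol is $\sigma h$, where
$$
h(p)=\frac1{e(p)-z},\qquad e(p)=\sum_{i=1}^3(2-2\cos p_i).
$$
Integrals in $p$ are over $[-\pi,\pi]^3$ with normalised measure, and $|p|$ is the Euclidean norm. Since $N^{230}\le\lambda^{-1/100}$, it suffices to gain fixed powers of $\lambda$.

\subsection{The diagonal and the fourth moment}
The bound $|e^{it\Delta}(0,0)|\le C(1+|t|)^{-3/2}$ shows that $I$ is $\frac12$-H\"older on the closed upper half-plane. So $G_{00}=-\zeta_*+O(\lambda^2)$. Both the offset and $|\beta|/b$ are therefore $O(\lambda^{1/2})$. Also $\|h\|_2^2=\Im I(z)/\Im z\asymp\lambda^{-2}$.

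Let $h_0=h\1_{[-1,1]^3}$, so that $h-h_0$ is bounded. On $[-1,1]^3$, we have $h_0=i\int_0^\infty e^{-it(e-z)}dt$. Split this integral at $t=\lambda^{-2}$ into an early part $h_1$ and a late part $h_2$. The second derivative of $2-2\cos$ is at least $1$ on $[-1,1]$. By van der Corput's lemma in each coordinate, the Fourier coefficients of $e^{-ite}\1_{[-1,1]^3}$ are $O(t^{-3/2})$. Hence $\|\check h_2\|_\infty\le C\lambda$, and since $|h_2|\le|h|$, we get $\|\check h_2\|_4^4\le C$.

Next, $|h_1|\le2\min(\lambda^{-2},|e-E|^{-1})$, and on $[-1,1]^3$ the density of the values $s$ of $e$ is $O(\sqrt s)$. By the Hausdorff--Young inequality,
$$
\|\check h_1\|_4^4\le\Big(\int|h_1|^{4/3}\Big)^3\le C\big(\lambda^{1/2}\lambda^{-2/3}+1\big)^3\le C\lambda^{-1/2}.
$$
We conclude that
\begin{equation}\label{init}
\sum_x|G_{0x}|^4\le C\lambda^{7/2}\le Cb^2\lambda^{1/2}.
\end{equation}

\subsection{The matrix $Q$}
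Up to $O(\lambda^2)$, the symbol of $Q$ is $\sigma^2h*h$. The terms involving $h-h_0$ are at most $C\sigma^2\|h\|_2\le C\lambda$. For the remaining one, van der Corput's lemma applies to the phase $te(p)+se(k-p)$, and gives
$$
|h_0*h_0(k)|\le C\int_0^\infty\!\!\int_0^\infty\frac{e^{-(t+s)\Im z}}{(1+t+s)^{3/2}}\,dt\,ds\le C\lambda^{-5/4}.
$$
So $\|Q\|\le C\lambda^{3/4}$, and (A2) holds.

\subsection{The network}
The symbol of $\mathsf L$ is $\ell(k)=P(0)-P(k)$, where
$$
P(k)=\sigma^2\int h(p)\ov{h(p+k)}\,dp,\qquad P(0)=c_0+O(\lambda^2).
$$
We claim that $|P(k)|\le C\lambda^{1/8}$ for $|k|\ge\lambda^{5/4}$. The measure $\sigma^2|h|^2dp$ has mass $O(1)$, of which $O(\lambda^{1/2})$ lies outside the shell $\{|e-E|\le\lambda^2\}$. Within the shell, its mass per unit solid angle is bounded. If both $p$ and $p+k$ belong to the shell, then $|p|^2$ and $|p+k|^2$ are $E+O(\lambda^2)$, so that
$$
\frac{p\cdot k}{|p||k|}=-\frac{|k|}{2\sqrt E}+O(\lambda^{1/4}).
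$$
This confines $p/|p|$ to a band of solid angle $O(\lambda^{1/4})$. The claim follows from the Cauchy--Schwarz inequality.

Since the conductances are non-negative, $\ell(jk)\le j^2\ell(k)$ for all integers $j$. The claim thus gives $\ell(k)\ge c\lambda^{-5/2}|k|^2$ for $|k|\le\lambda^{5/4}$. In particular $\ell\ge ce$, that is, $g\le C\gz$. Moreover,
$$
\langle f,gf\rangle=\int\frac{|\hat f|^2}{\ell}\le(1+C\lambda^{1/8})\frac{\|f\|^2}{c_0}+C\lambda^{15/4}\|f\|_1^2 .
$$
As $\lambda^{15/4}\asymp b^2\lambda^{3/4}$, this is (A3). Condition (A1) is trivial, so Proposition~\ref{first} and Theorem~\ref{induction} are proved.

\section{Back to the spectral measure}\label{s:spec}

For $\Im z>0$, let $\cG_z=(-\Delta-z\tau)^{-1}$. The Stieltjes transform of $\mu_x$ is
\begin{equation}\label{stieltjes}
\tau_x\cG_z(x,x)=\frac{\tau_x}{6-z\tau_x-\Sigma_x(z)},\qquad\Sigma_x(z)=\sum_{y\sim x}\psi^x_y,
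\end{equation}
where $\psi^x$ is the $\ell^2$ solution of $(-\Delta-z\tau)\psi=0$ off $x$ with $\psi_x=1$. It does not depend on $\tau_x$, and
\begin{equation}\label{imsigma}
\Im\Sigma_x(z)=\Im z\sum_{y\ne x}\tau_y|\psi^x_y|^2 .
\end{equation}

\begin{prop}\label{positive}
For every small $\lambda>0$, there is a sequence $\eta_n\to0^+$ such that
$$
\liminf_{n\to\infty}\E\big[\min\big(1,\Im\Sigma_0(\lambda+i\eta_n)\big)\big]>0.
$$
\end{prop}
\begin{proof}
Fix $n_0$ large in terms of $\lambda$. Constants $c',C'$ may depend on $\lambda$ and $n_0$. For $n>n_0$, let $K^*$ be the set of sites of $K_{n_0}$ whose coins all succeed between levels $n_0$ and $n$. Its density is $d^*=pd_{n_0}$, where $p=p_{n_0}\cdots p_{n-1}$. We have $K_n\subset K^*$, and by Theorem~\ref{induction},
$$
d^*-d_n\le Cd^*/N_{n_0},\qquad d^*\ge N^{-7000}.
$$
Let $y$ be uniformly distributed over a period, and $B=B(y,L)$. We modify the level-$n$ Green function $G^B$ in four successive steps:
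\begin{itemize}
\item $G^1$ is obtained by setting all $\zeta_x$ equal to $\zeta_*$;
\item $G^2$, by making all of $K^*$ terminals, with value $\zeta_*$;
\item $G^3$, by adding the potential $-i\eta\tau/\sigma$ at all sites;
\item $G^4$, by replacing $B$ with $\Z^3$.
\end{itemize}
Restricted to $K_n\cap B$, each has norm at most $1/b$. Let $[X]^2$ be the sum of $|X_{xx'}|^2$ over distinct $x,x'\in K_n\cap B$.

If $y$ is good, the rows indexed by $A_y$ move by $O(1/N_0)$ in $\ell^2(K_n\cap B)$ in the first step, as in the analysis of tuning. Then $[G^1]^2\ge|A_y|/2$, and so $\E[G^1]^2\ge cd^*L^3$. (Here and below, $\E[X]^2$ is the mean of $[X]^2$.) The second and fourth steps have ranks at most $|B\cap K^*\setminus K_n|$ and $CL^2$. Hence
$$
\E[G^2-G^1]^2+\E[G^4-G^3]^2\le Cb^{-2}\big(d^*L^3/N_{n_0}+L^2\big),
$$
which is a small fraction of $d^*L^3$ for $n_0$ and $n$ large.

For the third step, $G^3-G^2=i\eta\sigma^{-1}G^3\tau G^2$. As $\|\tau^{1/2}G^3\tau^{1/2}\|\le\sigma/\eta$, this identity and the Ward identity give
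$$
\tfrac14\|\tau^{1/2}G^3\1_{K^*}\|_\HS^2\le\|\tau^{1/2}G^2\1_{K^*}\|_\HS^2=b^{-1}\sum_{x\in B}\tau_x\Im G^2_{xx}.
$$
A squared Hilbert--Schmidt norm is at most the product of the operator and trace norms, so
$$
[G^3-G^2]^2\le C'\eta\sum_{x\in B}\tau_x\Im G^2_{xx}.
$$
Fix all variables except $\tau_x$. Then $K^*$ is determined outside $B(x,N_{n_0+1}^4)$, which leaves at most $C'$ possible sets. For each of those containing $x$, we have $\Im G^2_{xx}\le1/b$. For each of the others, $G^2_{xx}=\sigma/(a-\lambda\tau_x)$, where $\Im a\le0$ and $a$ does not depend on $\tau_x$. Summing over the possibilities and using Assumption~1, we get $\E(\tau_x\Im G^2_{xx})\le C'$. With $\eta=\eta_n=c'd^*$ and $c'$ small, we conclude that
\begin{equation}\label{G4}
\E[G^4]^2\ge cd^*L^3 .
\end{equation}

Let $x\in K^*$, and define $\tilde G$ like $G^4$ but with $x$ as the only terminal. Then $\tilde G_{\cdot x}=\tilde G_{xx}\psi^x$ with $z=\lambda+i\eta$, and $|\tilde G_{xx}|\le1/b$. Moreover,
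$$
G^4_{\cdot x}=\tilde G_{\cdot x}-G^4(\zeta_*-\omega)\1_{K^*\setminus\{x\}}\tilde G_{\cdot x}.
$$
Since $|\omega|\le CN_0$ on $K^*$ and $\|G^4|_{K^*}\|\le1/b$, it follows that
$$
\sum_{x'\in K^*\setminus\{x\}}|G^4_{x'x}|^2\le C'\min\Big(1,\sum_{x'\in K^*\setminus\{x\}}|\psi^x_{x'}|^2\Big).
$$
The function $\psi^x$ does not depend on the coins. Average over those tossed from level $n_0$ on, and use Jensen's inequality and \eqref{imsigma}. This gives
$$
\E[G^4]^2\le C'pL^3\,\E\min\big(1,(p/\eta)\Im\Sigma_0(\lambda+i\eta)\big).
$$
As $p/\eta$ and $p/d^*$ do not depend on $n$, comparison with \eqref{G4} ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda_0$ be such that Proposition~\ref{positive} holds on $(0,\lambda_0]$. For a cube $B$, the Schur complement formula reads
$$
\cG_z|_B=\big(-\Delta|_B-z\tau|_B-\Sigma_B(z)\big)^{-1}.
$$
The matrix $\Sigma_B$ is supported on the inner boundary of $B$, does not depend on $\tau|_B$, and is analytic with $\Im\Sigma_B\ge0$. By Fubini's theorem, for almost every $\lambda$, all the $\Sigma_B$ (including the $\Sigma_x$) almost surely have finite limits at $\lambda+i0$. Fix such a $\lambda\le\lambda_0$, and let $\cG$ and $\Sigma_B$ denote the boundary values. By Proposition~\ref{positive}, $\Im\cG(0,0)>0$ with positive probability. By ergodicity, almost surely $\Im\cG(x,x)>0$ for some $x$.

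We show that this then holds at $0$. Take $B$ with $0$ in its interior, and fix the environment outside $B$. Then $X=\cG|_B$ is a rational function of $\tau|_B$, and $\Im X_{xx}=\langle X_{\cdot x},(\Im\Sigma_B)X_{\cdot x}\rangle$. If this vanishes on a set of positive measure, then $(\Im\Sigma_B)X_{\cdot x}\equiv0$. Differentiating in $\tau_y$ for $y\sim x$, we get
$$
X_{yx}\,(\Im\Sigma_B)X_{\cdot y}\equiv0.
$$
If $x$ is interior to $B$, then $X_{yx}\not\equiv0$, as one sees by sending the other variables to infinity. So the vanishing propagates from $0$ to all interior sites. Letting $B$ grow, we obtain $\P[\Im\cG(0,0)=0,\ \Im\cG(x,x)>0]=0$ for every $x$. Hence $\Im\Sigma_0(\lambda+i0)>0$ almost surely.

Let $\mathcal N$ be the set of $\lambda\in(0,\lambda_0]$ at which $\Sigma_0$ has no finite limit with positive imaginary part. It does not depend on $\tau_0$, and by Fubini's theorem it is almost surely Lebesgue-null. On $(0,\lambda_0]\setminus\mathcal N$, the transform \eqref{stieltjes} has a finite limit with positive imaginary part. So the absolutely continuous part of $\mu_0$ has positive density almost everywhere in $(0,\lambda_0]$, and the singular part in this interval is carried by $\mathcal N$.

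Finally, for $t_1>1$ and $\Re z>0$, comparison with the Poisson kernel gives
$$
\int_1^{t_1}\Im\frac{t}{6-zt-\Sigma_0(z)}\,dt\le\frac{\pi t_1^2}{\Re z}.
$$
The integral of $\mu_0$ over $\tau_0\in[1,t_1]$ is therefore absolutely continuous on $(0,\infty)$. Since $\tau_0$ has a density, $\mu_0(\mathcal N)=0$ almost surely. There is no atom at $0$, because no non-zero harmonic function is square-summable. By stationarity the same holds for every $\mu_x$, and the vectors supported at single sites span $\ell^2(\Z^3,\tau)$.
\end{proof}

\end{document}
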